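\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{inthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbf T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\ff}{\mathbf f}
\newcommand{\bp}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}

\title{Non-K\"ahler Fibers in One-Parameter Families of Compact Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

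\begin{document}

\begin{abstract}
We prove that if one fiber of an analytic family of compact complex manifolds over a connected curve is K\"ahler, then the non-K\"ahler fibers are isolated. No polarization is assumed, and no condition is placed on the special fibers. For one-parameter families this proves a conjecture of Demailly and P\u aun with a discrete exceptional set in place of a countable one. Near any fiber we construct K\"ahler forms with a uniform lower bound and with potentials of logarithmic size. The main tools are a \L ojasiewicz inequality for sequences of Bergman kernels and a fiber-integral estimate on the square of a manifold.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

An analytic family is a proper holomorphic submersion $\pi:\X\to B$ with connected fibers $X_t$. By Kodaira--Spencer \cite{KS}, the set of $t$ for which $X_t$ is K\"ahler is open in the classical topology. Hironaka's example \cite{Hi62} shows that it need not be closed. Demailly and P\u aun \cite[Section~5]{DP} conjectured that, if this set is nonempty and $B$ is connected, its complement lies in a union of at most countably many proper analytic subsets. We prove that over a curve it is open in the analytic Zariski topology.

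\begin{inthm}\label{main}
Let $\pi:\X\to B$ be an analytic family over a connected Riemann surface. If one fiber is K\"ahler, then
$$\{t\in B: X_t\text{ is not K\"ahler}\}$$
is a closed discrete subset of $B$, and every fiber belongs to the Fujiki class $\mathcal C$.
\end{inthm}

In particular, such a family over a compact curve has finitely many non-K\"ahler fibers. By Hironaka's example the exceptional set can be nonempty. The proof also controls the K\"ahler forms near an exceptional fiber.

\begin{inthm}\label{quantitative}
In the situation of Theorem~\ref{main}, let $t$ be a coordinate centered at any point of $B$, and let $\omega$ be a Hermitian form on $\X$. There are a constant $A$ and a smooth real $(1,1)$-form $\theta$ near $X_0$, closed on the fibers, such that for all small $t\ne0$ some $\varphi_t\in C^\infty(X_t)$ satisfies
$$\theta|_{X_t}+\sqrt{-1}\partial\bp\varphi_t\ge A^{-1}\omega|_{X_t},\qquad|\varphi_t|\le A\log(1/|t|).$$
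\end{inthm}

Earlier work concerns a single limit or the very general fiber. Limits of projective manifolds were studied by Popovici \cite{Po13} and Barlet \cite{Ba15}. Liu and Shen \cite{LS1} proved that a strongly Gauduchon limit of compact hyperk\"ahler manifolds is bimeromorphic to a hyperk\"ahler manifold, which is a case of a conjecture of Soldatenkov--Verbitsky \cite{SV}. Li \cite{Li1} proved that limits of K\"ahler manifolds with $c_1=0$ belong to $\mathcal C$, and gave non-K\"ahler examples in \cite{Li2}. General families with a K\"ahler fiber are the subject of the recent preprint \cite{LS2}. We do not use these results, and we claim no priority for the assertion about $\mathcal C$ or for the K\"ahlerness of the very general fiber. The new point is that non-K\"ahler fibers cannot accumulate. Koll\'ar \cite{Ko} studies the corresponding question for projectivity of algebraic spaces.

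Over a connected base of any dimension, Theorem~\ref{main} applied to disks shows that a nonempty K\"ahler locus is dense and that all fibers belong to $\mathcal C$. We do not prove that the non-K\"ahler locus is analytic when $\dim B>1$.

A priori there are countably many obstructions, because a special fiber may acquire a subvariety of arbitrarily large volume. If every bounded family of subvarieties carries K\"ahler currents with a \emph{uniform} lower bound, only subvarieties of bounded volume matter. The usual constructions of K\"ahler currents \cite{DP,Ch,Po16} need bounds for the masses $\int T^{d-1}\wedge\omega$. These masses are not cohomological, and Hermitian Monge--Amp\`ere masses can be unbounded \cite{XZ}. Liu and Shen meet the same difficulty for the volumes of graphs \cite{LS1}.

We start, as in \cite{DP}, from a potential on $V\times V$ with a logarithmic pole along the diagonal. It is chosen in terms of a Gauduchon form, so that on most slices $\{x\}\times V$ the pole is isolated at a controlled scale. We then truncate it so that it is very negative only near a K\"ahler hypersurface, where a Hermitian form can be taken almost closed. Integration over the second factor gives the required lower bound.

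Several ideas are borrowed. Lemma~\ref{wells} uses the envelopes $P(bu-(b-1)v)$ of Darvas--Di Nezza--Lu \cite{DDL}. Proposition~\ref{Loj} is modeled on Hironaka's flattening \cite{Hi75}. The regularization and gluing follow Demailly \cite{De} and P\u aun \cite{Pa}. The study of a relative Gauduchon mass as a function on the base goes back to \cite{Po13,Ba15}.

Section~\ref{prelim} collects the facts on envelopes. Sections~\ref{Loj section} and~\ref{fiber section} prove the \L ojasiewicz inequality and the fiber-integral estimate. Section~\ref{limit section} shows that a limit of K\"ahler manifolds with bounded classes belongs to $\mathcal C$. Section~\ref{uniform section} proves the uniform lower bound near such a limit, and Section~\ref{period section} produces the bounded classes. The proofs are completed in Section~\ref{proof section}.

\section{Preliminaries}\label{prelim}

We write $dd^c=\sqrt{-1}\partial\bp$ and $\theta_u=\theta+dd^cu$. The letter $\omega$ denotes a fixed Hermitian form on the manifold under discussion, $\rmax$ a regularized maximum, and $\av$ an average. Positive constants $A,C,c$ may change from line to line. Unless stated otherwise, $n$ is the dimension of the fibers of $\pi$.

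\subsection{The Fujiki class}

A Gauduchon form on a compact $d$-fold is a positive definite $dd^c$-closed $(d-1,d-1)$-form. By Lamari's lemma \cite{La}, a smooth real $(1,1)$-form $\gamma$ admits a distribution $u$ with $\gamma_u\ge0$ if $\int\gamma\wedge\Omega\ge0$ for every Gauduchon form $\Omega$.

The class $\mathcal C$ is stable under taking subvarieties and holomorphic images \cite{Fu,Va}. A compact manifold belongs to $\mathcal C$ if and only if it carries a K\"ahler current, and it then becomes K\"ahler after finitely many blowups with smooth centers \cite{DP}.

\begin{lemma}\label{cover}
Let $Z$ be a nowhere dense compact analytic subset of a manifold $\Y$, with components in $\mathcal C$. There are finitely many modifications $\Y_i\to\Y$, isomorphic off $Z$, and smooth compact K\"ahler hypersurfaces $F_i=\{s_i=0\}\subset\Y_i$ over $Z$, such that
$$\min_i|s_i|\le C\dist(\cdot,Z)^{1/C}\quad\text{off }Z.$$
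Put $\sigma_i=(|s_i|^2+\delta^2)^{1/2}$. There are Hermitian forms $\kappa_i=\kappa_i^0+c\,dd^c\sigma_i\ge\kappa_i^0/2$ on $\Y_i$ such that, uniformly in $0<\delta\le1$,
\begin{equation}\label{torsion}
dd^c\log\sigma_i\ge-C\kappa_i,\qquad|d\kappa_i|_{\kappa_i}+|dd^c\kappa_i|_{\kappa_i}\le C\sigma_i^{1/2}.
\end{equation}
All estimates are over a fixed compact subset of $\Y$.
\end{lemma}

\begin{proof}
Suppose $Z$ irreducible. Blowups over a proper analytic subset $Z_1\subset Z$ make its strict transform smooth and K\"ahler. One more blowup gives a K\"ahler hypersurface $F=\{s=0\}$. The preimage of $Z$ lies in the union of $F$ and the preimage of $Z_1$, so $|s|\dist(\cdot,Z_1)\le C\dist(\cdot,Z)^{1/C}$. The first assertion follows by induction on $\dim Z$.

Choose $\kappa^0$ Hermitian with K\"ahler restriction to $F$. Each term of $d\kappa^0$ and $dd^c\kappa^0$ is $O(|s|)$ or contains $\nabla s$ or its conjugate. Since $dd^c\sigma\ge c\sigma^{-1}\sqrt{-1}\nabla s\wedge\overline{\nabla s}-C\kappa^0$, we have $|\nabla s|_\kappa\le C\sigma^{1/2}$. This gives \eqref{torsion}.
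\end{proof}

We normalize $\sigma_i\le1/2$. When $Z$ is empty we take $\sigma=1/2$ and $\kappa=\omega$.

\subsection{Envelopes}

Let $\theta$ represent a K\"ahler class on a compact manifold $Y$ of dimension $n$. For continuous $h$, the largest $\theta$-psh function $P(h)\le h$ is continuous, and $\theta_{P(h)}^n$ is carried by $\{P(h)=h\}$. If $h$ is smooth, then \cite{Be}
$$\nu_h:=\theta_{P(h)}^n=\mathbf 1_{\{P(h)=h\}}\theta_h^n.$$
If $u\le v$ are bounded and $\theta$-psh, then $\theta_u^n\le\theta_v^n$ on $\{u=v\}$; see \cite{DDL}.

On a product $Y\times Y'$ we use the sum of the two forms. Let $h,h',H$ be smooth on $Y$, $Y'$ and $Y\times Y'$, and put $\Phi=P(\min(h+h',H))$. Splitting the total mass of $\Phi$ between its two contact sets gives
\begin{equation}\label{cost}
(\nu_h\otimes\nu_{h'})\{\Phi<h+h'\}\le\int_{\{H\le h+h'\}}\bigl|\theta_H^{\dim Y+\dim Y'}\bigr|.
\end{equation}

On the square of a manifold $\V$, let $\mathfrak d\ge0$ be a smooth function vanishing only on the diagonal $\Delta_\V$, obtained by patching the functions $|z(x)-z(y)|^2$. Put $\Psi_r=\log(\mathfrak d+r^2)$. On compact sets $dd^c\Psi_r\ge-C\omega$ \cite[Lemma~2.1]{DP}. For small $r$, the Hessian of $\Psi_r$ in $x$ is at least $cr^{-2}\omega$ where $\mathfrak d\le Cr^2$.

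\begin{lemma}\label{diagonal}
Let $V$ be a compact $d$-dimensional submanifold in a fixed compact part of $\V$, and let $\gamma$ be a real $(1,1)$-form on $V\times V$ with $|\gamma|\le A$. For $0<\tau\le1$,
$$\lim_{\delta\to0}\limsup_{r\to0}\int_{(V\times V)\cap\{\mathfrak d<\delta\}}|(\gamma+\tau dd^c\Psi_r)^{2d}|\le C_A\,\tau^d\operatorname{vol}\mathbb P(TV).$$
\end{lemma}

\begin{proof}
On the blowup of the diagonal, $\mathfrak d=|s|^2$ for a smooth metric on the exceptional line bundle, of curvature $\chi$, and
$$dd^c\Psi_r=\frac{r^2\sqrt{-1}\nabla s\wedge\overline{\nabla s}}{(|s|^2+r^2)^2}-\frac{|s|^2}{|s|^2+r^2}\chi.$$
The limit is therefore at most $C\tau\sup_{0\le a\le\tau}\int_{\mathbb P(TV)}|(\gamma-a\chi)^{2d-1}|$. On $\mathbb P(TV)$ the form $\gamma$ has rank at most $d$, so the integrand is $O(\tau^{d-1})$.
\end{proof}

The next lemma says that independent poles remove contact mass additively.

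\begin{lemma}\label{wells}
Let $K_0\subset Y$ be compact, let $O_1,\dots,O_N\subset Y$ be disjoint open sets with union $O$, and let $m_i$ be a probability measure with compact support in $O_i$. Let $a,L,C_0>0$, and assume:
\begin{enumerate}
\item[(i)] $\int u\,dm_i\ge\sup_{K_0\cup O}u-C_0L$ for every $\theta$-psh $u$;
\item[(ii)] there are $\theta$-psh $w_i\le0$ with $w_i\le-aL$ on $O\setminus O_i$ and $\int w_i\,dm_i\ge-aL/2$.
\end{enumerate}
Then every $\theta$-psh $g\le0$ with $g\le-aL$ on $O$ satisfies
$$\nu_0\{g<0\}\ge N\nu_0(K_0)(1+2C_0/a)^{-n}.$$
\end{lemma}

\begin{proof}
Choose cutoffs $\chi_i$ supported in $O_i$ and equal to $1$ on the support of $m_i$. Put
$$u=P\Bigl(-aL\sum_l\chi_l\Bigr),\qquad u_i=P\Bigl(-aL\sum_{l\ne i}\chi_l\Bigr)\ge\max(u,w_i).$$
Since $g\le u$, we have $\theta_u^n=\nu_0$ on $\{g=0\}$. Hence $\sum_i\theta_u^n(O_i)\le\nu_0\{g<0\}$.

Let $b>1+2C_0/a$ and $v=P(bu-(b-1)u_i)$. Then $\int v\,dm_i\le-(b+1)aL/2$, so $v<-aL$ on $K_0\cup O$ by (i). The function $v/b+(1-1/b)u_i$ is at most $u$, with equality on the support of $\theta_v^n$. Thus $\theta_v^n\le b^n\theta_u^n$. At $\theta_v^n$-almost every point outside $O_i$, it follows that $v=u=u_i=-aL\sum\chi_l\ge-aL$. Such a point lies outside $K_0\cup O$, so $v=0=P(0)$ there. Consequently
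$$\int_Y\theta^n\le b^n\theta_u^n(O_i)+\nu_0(Y\setminus K_0),$$
that is, $\theta_u^n(O_i)\ge b^{-n}\nu_0(K_0)$.
\end{proof}

A pole along a curve removes more mass than a pole at a point. For measures $\nu',\nu$ with bounded densities $k',k$ on a fixed $d$-dimensional manifold, put
$$b_N(s)=\int\min_{y\in\B(x,3Ns)}\nu(\B(y,s))\,d\nu'(x).$$
This is continuous under weak convergence with uniformly bounded densities. By Lebesgue differentiation,
\begin{equation}\label{Lebesgue}
\lim_{s\to0}s^{-2d}b_N(s)=c_d\int k'k\qquad\text{for every }N.
\end{equation}

\begin{lemma}\label{removal}
Let $\Phi(x,y)\le0$ satisfy $dd^c_y\Phi\ge-A\omega$. Let $m$ be large and $s=c_Am^{-1/2}$. Suppose that each $x$ is joined to $\partial\B(x,3Ns)$ by a continuum, and that each point $y$ of this continuum satisfies $\Phi(x,\cdot)\le m^{-1}\log r$ on $\B(y,r)$ for some $r\le1/m$. Then $(\nu'\otimes\nu)\{\Phi<0\}\ge Nb_N(s)$.
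\end{lemma}

\begin{proof}
In coordinates centered at $y$, the supremum of $\Phi(x,\cdot)+C|z|^2$ over $\B(y,s)$ is convex in $\log s$. Comparing the radii $r$ and $m^{-1/2}$ gives $m\Phi(x,\cdot)\le C+\log(s\sqrt m)<0$ on $\B(y,s)$. Take $N$ such points $y$ at distances $3s,6s,\dots,3Ns$ from $x$.
\end{proof}

\subsection{Moderate and negligible sequences}

Fix $t_j\to0$ with $t_j\neq0$, and a nonprincipal ultrafilter on the indices. Limits are taken along it, and assertions about sequences are meant for a set of indices in it. Constants do not depend on $j$, and we often omit $j$. Put $\ell=\log(1/|t_j|)$. A sequence is \emph{moderate} if it is $O(|t_j|^{-A})$ for some $A$, and \emph{negligible} if it is $O(|t_j|^A)$ for all $A$.

A sequence of compact analytic sets is \emph{bounded} if it stays in a compact set and the sum of the volumes of its irreducible components is bounded. Its components then converge in the Barlet space \cite{Ba75,Fu}. Holomorphic images of bounded sequences are bounded, by the coarea formula and Lelong's lower bound for the volumes of the fibers.

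We use two facts on relatively compact subanalytic families \cite{BM,YC}: the fibers of a given dimension have bounded volume, and \L ojasiewicz's inequality holds. In particular, let $W_j$ be bounded. Patching local equations of the incidence graphs of the Barlet spaces gives functions $\lambda_W$, smooth off $W=W_j$, with
\begin{equation}\label{lambda}
dd^c\lambda_W\ge-C\omega,\qquad C\log\dist(\cdot,W)-C\le\lambda_W\le\log\dist(\cdot,W)-1.
\end{equation}
Distances are truncated at $1$.

\begin{lemma}\label{generic}
Let $p_j\to p_0$ in a reduced complex space. After a negligible displacement, the $p_j$ lie in an irreducible germ $P$ at $p_0$, and their distance to each proper analytic subgerm of $P$ is not negligible. If $t$ is a holomorphic function and $t(p_j)-t_j$ is negligible, we may also arrange $t(p_j)=t_j$.
\end{lemma}

\begin{proof}
Choose $P$ of minimal dimension with $\dist(p_j,P)$ negligible. In the second assertion $t$ is not constant on $P$, so the distance from $p_j$ to the singular and critical loci is at least $|t_j|^A$. The implicit function theorem then applies with moderate constants.
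\end{proof}

We call such a sequence \emph{generic} in $P$.

\section{A \L ojasiewicz inequality for sequences of Bergman kernels}\label{Loj section}

Let $K$ be a compact subset of a manifold $\Y$, covered by finitely many open sets $U_a$. A \emph{presentation} is a collection of uniformly bounded holomorphic maps $\ff_{a,j}$ from $U_a$ to a Hilbert space such that, near each point of $U_a\cap U_b$, one has $\ff_{a,j}=A_j\ff_{b,j}$ with uniformly bounded holomorphic operators $A_j$. The norm $|\ff|$ is well defined up to bounded factors. The limits of the functions $\langle\ff_{a,j},v_j\rangle$, with $v_j$ bounded, generate a coherent ideal $J$. We require that its zero set lie in $K$.

\begin{proposition}\label{Loj}
For every presentation there are a bounded sequence $W_j$, a negligible sequence $\epsilon_j$ and a constant $A$ such that, near $K$,
$$|t_j|^A\dist(\cdot,W_j)^A-\epsilon_j\le|\ff_j|\le A\dist(\cdot,W_j)+\epsilon_j.$$
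\end{proposition}

We use the following results of Douady \cite[Sections~3 and 7--9]{Do}. For a closed polydisk $P$, let $\mathsf B(P)$ be the Banach algebra of continuous functions holomorphic inside.
\begin{enumerate}
\item[(D1)] Given a finite free resolution $(d_i)$ of $\OO/J$, each point has arbitrarily small \emph{privileged} polydisk neighborhoods $P$, on which $(d_i)$ induces a split resolution over $\mathsf B(P)$.
\item[(D2)] Let $S$ be the Banach analytic space defined by an equation $F(u)=0$. A holomorphic map vanishing on $S$ is locally of the form $\Lambda(u)F(u)$. Suppose that a quotient $\mathcal F$ of $\OO_{S\times\Y}$ is locally the cokernel of a finite free complex which restricts at $u_0$ to a resolution of $\OO/J$. Then $\mathcal F$ is anaflat near $u_0$. For privileged $P$ it defines, functorially, a Banach bundle on $S$ near $u_0$ with fiber $\mathsf B(P)/J\mathsf B(P)$ at $u_0$.
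\item[(D3)] If moreover $\mathcal F$ has proper support over $S$, it is induced by a morphism from $S$ to the Douady space of $\Y$, which is finite-dimensional.
\end{enumerate}

\begin{proof}
Cover $K$ by the interiors of finitely many privileged polydisks $P$. Near each of them, choose a finite row $g$ of functions $\langle\ff,v\rangle$ whose limit $d_1$ generates $J$, and extend $d_1$ to a resolution. By (D1) and perturbation there are uniformly bounded division operators
$$f=g\,q(f)+\rho(f),\qquad f\in\mathsf B(P),$$
with $\rho(f)$ in a fixed complement of $J\mathsf B(P)$. They also act on Hilbert-valued functions. Put $R=d_2-q(gd_2)$, so that $R\to d_2$ and $gR=\rho(gd_2)$. Let $\epsilon$ be the maximum over all $P$ of $\|\rho(\ff)\|$ and $\|gR\|$. Then $\epsilon\to0$. Since $g$ is bounded below on a complement of $\ker d_1$, we also have
\begin{equation}\label{syzygy}
a=Rb+O(\|ga\|)\quad\text{for some }b=O(\|a\|)
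\end{equation}
for every column $a$ over $\mathsf B(P)$.

Say that the presentation is \emph{flat modulo} $\delta_j\to0$ if near every point one has $\ff=gq+O(\delta)$ with $q$ bounded, and $gR'=O(\delta)$ for some $R'\to d_2$. It is flat modulo $\epsilon$.

Suppose that it is flat modulo $\delta$. Applying \eqref{syzygy} and its analogues in higher degree, we lift each local resolution to matrices whose successive products are $O(\delta)$. On overlaps the rows $g$ are bounded multiples of one another up to $O(\delta)$. After shrinking, these finitely many matrices form a convergent sequence $u_j\to u_0$ in a Banach space. The exact relations define an equation $F(u)=0$ with $F(u_j)=O(\delta)$. On $S=\{F=0\}$ the rows generate an ideal to which (D2) and (D3) apply. We draw two conclusions.

First, $\epsilon=O(\delta)$. Indeed, let $f$ be a bounded sequence of the form $\langle\ff,v\rangle$, or an entry of $gd_2$, near some $P$. Adjoin to $u$ the function $f$, the row $g$ near $P$, and the local relations expressing them in terms of the other rows. On $S$, both $f$ and $g\,q(f)$ map to zero in the bundle of (D2). The fixed complement maps isomorphically onto that bundle. Hence $\rho(f)$ vanishes on $S$, and is $O(\delta)$ at $u_j$.

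Second, embed the Douady space near $J$ in $\C^N$, and let $G(c,z)$ be local generators of the universal ideal. By (D3) there are $c_j\in\C^N$ satisfying its equations up to $O(\delta)$, such that $G(c_j,\cdot)$ and $g$ are bounded multiples of one another up to $O(\delta)$. If $\delta$ is negligible, \L ojasiewicz's inequality moves $c_j$ into the Douady space by a negligible amount. Let $W_j$ be the support of $c_j$. Flat maps are open, so $\dist(z,W_c)$ is continuous in $(c,z)$, and
$$C^{-1}\dist(z,W_c)^C\le|G(c,z)|\le C\dist(z,W_c).$$
This proves the proposition when $\epsilon$ is negligible.

If $\epsilon$ is not negligible, put $\ff'=(g,\rho(\ff)/\epsilon,gR/\epsilon)$ on the interior of each $P$. This is again a presentation. Indeed, on an overlap with another polydisk $\tilde P$, the maps $\rho(\ff)$ and $gR$ are bounded multiples of $\tilde\ff=\tilde g\tilde q+\tilde\rho(\tilde\ff)$. They are $O(\epsilon)$, so \eqref{syzygy} expresses their quotients by $\epsilon$ as bounded multiples of $\tilde\ff'$. Also $\epsilon|\ff'|\le C|\ff|\le C'|\ff'|$, so it suffices to treat $\ff'$.

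The limit ideal $J'$ strictly contains $J$. Otherwise, on small privileged polydisks, the remainders of $\rho(\ff)/\epsilon$ and $gR/\epsilon$ on division by $g$ would tend to zero. Correcting $q$ and $R$, we would find that $\ff$ is flat modulo some $\delta=o(\epsilon)$, contrary to the first conclusion. Increasing chains of coherent ideals stabilize near $K$, so the process stops.
\end{proof}

Let $p:\V\to C$ be a proper holomorphic map of manifolds. Let $c_j$ converge in $C$, at non-negligible distance from the critical values. We call a connected component $V=V_j$ of $p^{-1}(c_j)$ a \emph{moderate fiber}, and put $d=\dim V$. The Jacobian of $p$ is at least $|t_j|^A$ on $p^{-1}(c_j)$. Hence near each of its points $V$ is a graph of small slope over a ball of radius $R_0=|t_j|^A$, with moderate derivatives. Balls in $V$ are taken in these charts. The square $V\times V$ is also a moderate fiber.

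We include the \emph{constant case}, in which $V=\V$ is a fixed compact manifold. There $O(\ell)$ is to be read as $O(1)$.

\begin{lemma}\label{Bergman}
Fix a smooth real $(1,1)$-form $\gamma$ on $\V$, $\eta>0$ and $m\ge1$. To every $\gamma$-psh $\varphi\le1$ on $V$ one can attach a presentation $\ff$ and a function
$$\psi=\mathcal B_m\varphi=\tfrac2m\log|\ff|+O(\ell)$$
on $V$ with the following properties.
\begin{enumerate}
\item[(a)] $\varphi(y)-O(\ell)\le\psi(y)\le\av_{\B(y,r)}\varphi+\frac{2d}m\log\frac1r+O(\ell)$ for $r\le R_0$. The ball may be replaced by a product of balls.
\item[(b)] $\gamma+dd^c\psi\ge-\eta\omega$ if $m$ is large.
\item[(c)] Let $\Theta$ be a smooth closed $(1,1)$-form on a manifold $M$. If $\varphi$ is smooth on $M\times V$ and $\Theta+\gamma+dd^c\varphi\ge0$, then the fiberwise $\psi$ is smooth and $\Theta+C\omega_\V+dd^c\psi\ge0$.
\item[(d)] If $\sup\varphi\ge-O(\ell)$, there is a bounded sequence $W$ of dimension less than $d$, negligibly close to $V$, for which the inequalities of Proposition~\ref{Loj} hold on $V$.
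\end{enumerate}
In the constant case, for fixed $\varphi$, (d) is the usual \L ojasiewicz inequality for $W=\{\ff=0\}$.
\end{lemma}

\begin{proof}
Cover the limit fiber by coordinate balls $U_a$ of small radius $\varepsilon$, whose thirds still cover. Choose quadratic functions $\rho_a$ with $\gamma<dd^c\rho_a<\gamma+\eta'\omega$. Let $H_a$ be the space of holomorphic functions on $V\cap U_a$ with norm
$$\|f\|^2=\int_{V\cap U_a}|f|^2e^{-m(\varphi+\rho_a)}\,|dz/dp|^2.$$
Let $K_a$ be its Bergman kernel and $\psi_a=\frac1m\log K_a-\rho_a$.

We use the Ohsawa--Takegoshi theorem in the following form \cite{OT,Ma}. Let $F$ be a bounded holomorphic map from a Stein manifold to $\C^k$, submersive along $F^{-1}(0)$. For any psh weight, an $L^2$ holomorphic top form $\beta$ on $F^{-1}(0)$ has an $L^2$ extension equal to $\beta\wedge dF$ along $F^{-1}(0)$, with a constant depending only on $k$ and $\sup|F|$.

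Extension from a point gives the first inequality in (a) for $\psi_a$. The second follows from the mean-value inequality for $\log|f|$ and Jensen's inequality.

Next let $U\Subset U_a\cap U_b$ be a ball. Extend from the diagonal of $(V\cap U_b)\times U$, with $F=w-z$. This writes each $f\in H_a$ on $V\cap U$ as $\sum a_if_i$, where $(f_i)$ is an orthonormal basis of $H_b$ and $\sum\|a_i\|^2_{L^2(U)}\le C\|f\|^2$. Since $\rho_a-\rho_b$ is pluriharmonic up to $O(\eta'\varepsilon^2)$, the same argument gives
$$|\psi_a-\psi_b|\le C\eta'\varepsilon^2+C_\varepsilon/m$$
on overlaps of slightly smaller balls. As in \cite{De}, put $\psi=\rmax_a(\psi_a+\chi_a)$ with cutoffs $\chi_a$ of this size. This proves (a), and (b) for small $\eta'$. Part (c) follows from the plurisubharmonic variation of Bergman kernels \cite{Bn,GZ}.

Extend the basis of $H_a$ by zero to the other components of the fiber, and then to $U_a$ by a bounded linear operator, using $F=p-c_j$. The relations above hold for the extensions up to functions vanishing on the fiber. By Skoda's division theorem \cite{Sk} and the lower bound for the Jacobian, these are moderate multiples of $p-c_j$. Hence $|t_j|^A$ times the extended basis, together with $p-c_j$, is a presentation for large $A$.

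Apply Proposition~\ref{Loj}. Each component of $W_j$ lies in a fiber negligibly close to $p^{-1}(c_j)$. Discard those close to components other than $V$. A remaining component of dimension $d$ would make $\ff$ negligible on $V$, contrary to (a). This proves (d).
\end{proof}

\begin{corollary}\label{Lelong}
There is $C_0$ such that $\av_{\B(y,r)}u\ge\sup_Vu-C_0\log(1/r)$ for all $\gamma$-psh $u$ on $V$, all $y\in V$ and all $r\le R_0^2$.
\end{corollary}

\begin{proof}
It suffices to find a constant for each sequence $(u_j,y_j)$ with $\sup u_j=0$. Apply the lemma with $m=1$. The set $W$ is covered by $Cs^{2-2d}$ balls of radius $s$, so some point of $\B(y,R_0/4)$ is at non-negligible distance from it. By (a) and (d), $\av_{\B(y,R_0/4)}u\ge-O(\ell)$. Convexity of the averages in $\log r$ gives the result.
\end{proof}

\section{Fiber integrals and positivity}\label{fiber section}

Let $M$ be a complex manifold, $V$ a compact $d$-fold and $p_*$ integration over $V$. Let $\Theta\ge0$ be a smooth closed $(1,1)$-form on $M$.

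\begin{lemma}\label{Stokes}
Let $\kappa$ be a Hermitian form on $V$, and let $f\le0$ be smooth on $M\times V$. Assume that
$$\beta=\Theta+\kappa+dd^cf\ge0,\qquad|d\kappa|_\kappa+|dd^c\kappa|_\kappa\le Ae^{f/2},\qquad\int_V\kappa^d\le A.$$
Put $\Sigma_k=\beta^k\wedge\kappa^{d-k}$ and $J_k=p_*(\kappa\wedge\Sigma_k)$. Then there are $C=C(A,d)$ and $U\in C^\infty(M)$ such that
$$p_*\Sigma_k\le C,\qquad J_k\le C\Theta+dd^cU\qquad(0\le k\le d).$$
\end{lemma}

\begin{proof}
Put $G_k=p_*(e^{f/2}\sqrt{-1}\partial f\wedge\bp f\wedge\Sigma_k)$. Since $d\beta=d\kappa$, each derivative of $\Sigma_k$ contains a factor $d\kappa$ or $dd^c\kappa$. Products of semipositive $(1,1)$-forms are strongly positive. Hence, by the Cauchy--Schwarz inequality, all terms of $dd^cp_*(e^{f/2}\Sigma_k)$ and $dd^cp_*(f\Sigma_k)$ in which $\Sigma_k$ is differentiated are bounded on both sides by
$$\tfrac18(G_k+G_{k-1})+C(J_k+J_{k-1}+J_{k-2}).$$
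Here we use that $|f|e^{f/2}$ is bounded, and terms with negative index are zero. Since $dd^cf=\beta-\Theta-\kappa$, we obtain
$$\begin{aligned}
G_k&\le8\,dd^cp_*(e^{f/2}\Sigma_k)+C\Bigl((p_*\Sigma_k)\Theta+G_{k-1}+\sum_{l\le k}J_l\Bigr),\\
J_{k+1}&\le dd^cp_*(f\Sigma_k)+C\Bigl((p_*\Sigma_k)\Theta+G_k+G_{k-1}+\sum_{l\le k}J_l\Bigr).
\end{aligned}$$
The same computation on a single fiber, with one factor $\kappa$ fewer, bounds $p_*\Sigma_k$ by induction from $p_*\Sigma_0\le A$. Since $J_0=0$, the two inequalities then give the bound for $J_k$ by induction.
\end{proof}

Now let $V$ be a moderate fiber. Fix $N\ge2$, $0<\tau\le1$ and $0<\gamma<1/2$, and put $m=16d/\tau$. We say that $g$ has an \emph{isolated well of size $L$} at $e\in V$ if, with $\rho=e^{-\gamma L}$:
\begin{enumerate}
\item[(W1)] $g\le-3\tau L/4$ on $\B(e,2e^{-L})$;
\item[(W2)] there are no points $y_1,\dots,y_N$ with $|y_i-e|=i\rho/N$ such that $g\le-\tau L/8$ on all the balls $\B(y_i,2e^{-2dL})$.
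\end{enumerate}
The size $L$ is always taken so large that the terms $O(\ell)$ are small compared with $\gamma\tau L$.

\begin{proposition}\label{positivity}
Let finitely many pairs $(\sigma_i,\kappa_i)$ on modifications of $V$ satisfy \eqref{torsion}, $0<\sigma_i\le1/2$, $\kappa_i\ge c\omega$ and $\int\kappa_i^d\le C$. Let $g\le1$ be smooth on $M\times V$ with $\Theta+C\omega+dd^cg\ge0$. Let $b\ge1$ and $G\subset M^\circ\subset M$, with $M^\circ$ open. Assume that for $x\in G$ the function $g(x,\cdot)$ has an isolated well of some size $L$ at a point $e(x)$, and that some $\sigma_i$ is at most $e^{-L/b}$ on $\B_x=\B(e(x),\rho)$.

Let $\varpi_0,\varpi$ be semipositive forms on $M^\circ$, and let $q\in C^\infty(M^\circ\times V)$ satisfy
$$|q|\le C_q,\quad\sqrt{-1}\partial q\wedge\bp q\le C_q(\varpi+\omega),\quad
dd^cq\ge\Lambda\mathbf 1_{\{x\in G,\,y\in\B_x\}}\varpi_0-C\varpi-C_q\omega.$$
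Then there are $U\in C^\infty(M)$ and $U'\in C^\infty(M^\circ)$ such that $C'\Theta+dd^cU\ge0$, $|U'|\le C'$, and
$$C'\Theta+dd^c(U+U')\ge c\,b^{-d}\Lambda\mathbf 1_G\varpi_0-C\varpi.$$
Only $C'$ depends on $C_q$, and no constant depends on $b$, $\Lambda$, $\Theta$ or $g$.
\end{proposition}

\begin{proof}
Let $\psi=\mathcal B_mg$ fiberwise, and fix $x\in G$. By (W1) and Lemma~\ref{Bergman}(a), $\psi\le-\tau L/2$ on $\B(e(x),e^{-L})$. If $\psi(y)<-\tau L/4$, then $|\ff(y)|\le e^{-2dL+O(\ell)}$. As $\ff$ is Lipschitz, the same bound holds on $\B(y,2e^{-2dL})$, and so $g\le-\tau L/8$ there. By (W2), the component $O_x$ of $\{\psi<-\tau L/4\}$ containing $e(x)$ lies in $\B_x$.

Put $f_i=\rmax\bigl((\psi-A\ell)/b,\log\sigma_i\bigr)\le0$ and $\beta_i=\Theta+C\kappa_i+dd^cf_i\ge0$. Lemma~\ref{Stokes} applies to each $f_i$. For the index $i$ attached to $x$, the function $f_i$ is constant on $\partial O_x$. It is smaller by at least $\tau L/5b$ on $\B(e(x),e^{-L})$, whose capacity in $O_x$ is at least $cL^{-d}$. The comparison principle gives
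$$\int_{\{x\}\times\B_x}\beta_i^d\ge c\,b^{-d}.$$
Put $U'=\sum_ip_*(q\beta_i^d)$. By the hypothesis on $dd^cq$, the term $\sum_ip_*(dd^cq\wedge\beta_i^d)$ of $dd^cU'$ is at least $cb^{-d}\Lambda\mathbf 1_G\varpi_0-C\varpi$, up to a multiple of the forms $J_d$. The other terms contain a derivative of $\kappa_i$. By Cauchy--Schwarz they are bounded by $\varpi$ plus a multiple of the forms $J_k$. Lemma~\ref{Stokes} concludes.
\end{proof}

We will verify (W2) by Lemma~\ref{wells}, with $a=1/m$ and $L'=2dL$ in place of $L$. Note that $aL'=\tau L/8$. The functions $w_i$ come from the following construction.

\begin{lemma}\label{independent}
Put $\tau_0=N\tau$ and $m_0=16dm=256d^2N/\tau_0$. Let $\Phi_0\le0$ be quasi-psh on $V\times V$. Suppose that, for $y,y'\in\B(e,2\rho)$,
$$\begin{aligned}
\Phi_0(y,y')&\le\tau_0\log(|y-y'|+e^{-L'})+O(\ell),\\
\mathcal B_{m_0}\Phi_0(y,y')&\ge A\log|y-y'|-O(\ell)\quad\text{if }|y-y'|\ge\rho/N.
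\end{aligned}$$
Let $y_i$ be as in (W2), $\B_i=\B(y_i,e^{-L'})$, and
$$w_i=\frac1{N-1}\sum_{l\ne i}\av_{x\in\B_l}\Phi_0(x,\cdot).$$
If $\gamma$ is small in terms of $A$ and $\tau$, then $w_i\le-2aL'$ on $2\B_l$ for $l\ne i$, and $\av_{\B_i}w_i\ge-aL'/3$.
\end{lemma}

\begin{proof}
The first bound follows from $\tau_0/(N-1)>16a$. Lemma~\ref{Bergman}(a) on $\B_l\times\B_i$ gives $\av_{\B_i}w_i\ge-aL'/4-A\gamma L-O(\ell)$.
\end{proof}

\section{Limits of K\"ahler manifolds with bounded classes}\label{limit section}

\begin{theorem}\label{class C}
Let $X_j=X_{t_j}$, $t_j\to0$, be fibers of an analytic family. Suppose that closed forms $\theta_j$ representing K\"ahler classes on $X_j$ converge smoothly to a form $\theta$ on $X_0$ with $\int\theta^n>0$. Then $X_0$ belongs to $\mathcal C$.
\end{theorem}

Consider a modification $X'\to X_0$ and a simple normal crossing divisor on $X'$ containing the exceptional locus. A \emph{stratum} is a connected component $E$ of an intersection of $k\ge0$ of its components $E_1,\dots,E_k$. We prove that every stratum belongs to $\mathcal C$, by induction on $d=\dim E=n-k$. The case $d=0$ is trivial, and the case $k=0$ is the theorem.

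Principalizing a subvariety $Z\subsetneq E$ by blowups of $X'$ with centers in $E$ gives a stratum of dimension $d-1$ mapping onto $Z$. So we may assume that all proper subvarieties of $E$ belong to $\mathcal C$.

\subsection{Tubes around a stratum}

Let $e:\T\to E$ be the $(\C^*)^k$-bundle in the normal bundle $\bigoplus\OO(E_i)|_E$. Put $r_i=\log|\xi_i|^2$, where $\xi_i$ is the $i$th component. The forms $\gamma_i=dd^cr_i$ come from $E$. Put $\theta_s=\theta|_E+\sum s_i\gamma_i$. A \emph{cube} is the part of $\T$ where $r$ lies in a unit cube of $\R^k$. For a $(1,1)$-form $\beta$ on $E$ and functions $\chi_i$ of one variable,
\begin{equation}\label{toric}
\Bigl(e^*(\theta|_E+\beta)+dd^c\sum\chi_i(r_i)\Bigr)^n=c_{n,k}(\theta_s+\beta)^d\wedge\prod ds_i\wedge d\arg\xi_i,\qquad s_i=\chi_i'(r_i).
\end{equation}

A tubular neighborhood compatible with the $E_i$ embeds $\{r\in[-5R,-2R]^k\}$ in $X'$. On this region the two complex structures, and the forms $\theta$ and $e^*\theta|_E$, differ by $O(e^{-cR})$ in translation-invariant norms. For cubes $Q,Q'$ in it and $\theta$-psh $u$ on $X'$,
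\begin{equation}\label{Lipschitz}
\sup_{Q'}u\le\sup_Qu+S_0(1+\dist(Q,Q')),
\end{equation}
with $S_0$ independent of $u$ and $R$. Indeed, in a chart adapted to the $E_i$, the supremum of a local potential over $\{|z_i|^2\le e^{r_i}\}$ is convex and increasing in $r$. Its slopes are bounded, by compactness of normalized $\theta$-psh functions. Take the maximum over the charts, and use compactness of quasi-psh functions on a bounded union of cubes.

Let $D$ be the sum of the other components of the divisor. Choose $R=R_j\to\infty$ and $\varepsilon_j,\delta_j\to0$ slowly, with $\varepsilon_j\log(1/\delta_j)\ge R^2$. The part $\T_j$ of the region where $|s_D|>\delta_j$ then embeds in $X_j$ with the same estimates. By Hartogs' lemma, \eqref{Lipschitz} holds there for $\theta_j$-psh functions.

Change $\theta_j$ within its class so as to add $-\varepsilon_jdd^c\log|s_D|$ on $\T_j$. This adds only $O(\varepsilon_j)$ times a smooth form on $X'$. Every $\theta_j$-psh function is now at most $\sup_Qu-R^2+C$ on $Q\cap\{|s_D|=\delta_j\}$.

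The obstacles below are given on $\T_j$ or on products of such regions. By this estimate and \eqref{Lipschitz}, their envelopes do not touch them near the boundary. We extend them by such large values that there is no contact outside. Limits of psh functions are taken in $L^1_{\rm loc}$ off $D$ and extended across $D$. Fix $S\gg S_0$.

\subsection{The choice of a center}

\begin{lemma}\label{center}
There is $c_0>0$ such that for every $K$ there are arbitrarily small $\tau_0$, cubes $Q_j$ and bounded slopes $s_j$ with the following properties. Translate $Q_j$ to the origin and add $dd^c(s_j\cdot r)$ to $\theta_j$. Then:
\begin{enumerate}
\item[(i)] There are continuous $\theta_j$-psh $u_j$, bounded in $L^1(Q_j)$ independently of $K$ and $\tau_0$, with $u_j\le c_0\sum r_i+o(1)$ on compact sets.
\item[(ii)] There are functions on $X_j\times X_j$, $\theta_j$-psh in the second variable, which after a translation in the first variable converge to the pullback of a quasi-psh function $\Phi_0\le0$ on $E\times E$. It has Lelong number at least $2\tau_0$ along $\Delta_E$. No irreducible analytic set strictly containing $\Delta_E$ has Lelong number greater than $\tau_0/K$.
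\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in[-4,-3]^k$, put $q_a=SR|r/R-a|^2$. By \eqref{Lipschitz}, $|\nabla q_a|\le2S_0$ on the contact set of $q_a$. For $Q$ in a fixed grid of cubes, put $\nu_{a,Q}=R^ke_*(\nu_{q_a}|_Q)$. By \eqref{toric} these measures on $E$ have uniformly bounded densities. Choose $a,Q,Q'$ uniformly and independently at random. Since the total mass of $\nu_{q_a}$ is $\int\theta_j^n$, the expectation of $\nu_{a,Q}(E)$ is bounded below.

Let $\Sigma_Q$ be the convex hull of the slopes $\nabla q_a$ at the center of $Q$, over all $a$ with $\nu_{a,Q}\ne0$. The set of $s\in\Sigma_Q$ with $s+(c_0,\dots,c_0)\notin\Sigma_Q$ has volume $O(c_0)$. Replace $\nu_{a,Q}$ by zero when its slope lies in this set. For small $c_0$ the expected mass is still bounded below.

Consider the limit law of $(\nu_{a,Q'},\nu_{a,Q})$ in the weak topology. The two measures are independent and identically distributed for fixed $a$. Cauchy--Schwarz, applied after mollification, shows that $\int k'k$ has positive expectation under the limit law. Put $m=K/\tau_0$, and let $s=cm^{-1/2}$ be as in Lemma~\ref{removal}. By \eqref{Lebesgue}, for every $N'$ and all small $\tau_0$, the expectation of $N'b_{N'}(s)$ is at least $cN'(\tau_0/K)^d$.

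On $X_j\times X_j$ take $h=h'=q_a$ and
$$H=h+h'+\tau_0\Psi_\varepsilon(e(x),e(y))+M,$$
with $M$ large and $\varepsilon\to0$ slowly. Let $\Phi$ be the envelope in \eqref{cost}. By \eqref{toric} and Lemma~\ref{diagonal}, the quantity
$$\mathcal L=R^{2k}(\nu_{q_a}\otimes\nu_{q_a})\bigl((Q'\times Q)\cap\{\Phi<h+h'\}\bigr)$$
has expectation at most $C\tau_0^d$. Choose $N'$ large and then $\tau_0$ small. For each $j$ there is a triple $(a,Q,Q')$ with $N'b_{N'}(s)-\mathcal L\ge\tau_0^d$. Take $Q_j=Q$, and let $s_j$ be the slope of $q_a$ at its center.

The functions $q_a$ become affine on bounded sets as $R\to\infty$. Since $s_j+(c_0,\dots,c_0)\in\Sigma_Q$, a convex combination of normalized envelopes $P(q_{a'})$ touching their obstacles in $Q$ gives (i).

Subtract from $\Phi$ the affine part of $h+h'$ at $Q'\times Q$. The limit is not $-\infty$, because $\Phi$ touches $h+h'$ in $Q'\times Q$. It is nonpositive on $\T\times\T$, hence constant on the fibers. Call it $\Phi_0$. The bound $\Phi\le H$ gives its pole on $\Delta_E$. By Hartogs' lemma, the limit measures satisfy $(\nu'\otimes\nu)\{\Phi_0<0\}<N'b_{N'}(s)$. An irreducible set strictly containing $\Delta_E$ has a positive-dimensional fiber through each $(x,x)$. Lemma~\ref{removal} therefore gives the last assertion.
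\end{proof}

From now on we use this center, and write $\theta$ for the new limit form. Let $L_1$ be large. Let $h'=\sum\chi(r_i)$, where $\chi\ge0$ is convex, vanishes on $[-2L_1,0]$, and has slope $\pm S$ outside $[-2L_1-1,1]$. We claim that
\begin{equation}\label{corner}
\nu_{h'}(K_0)\ge v_0>0,\qquad K_0=\{|r|\le C\},
\end{equation}
for large $j$, with $C$ and $v_0$ independent of $L_1$, $K$ and $\tau_0$.

By Yau's theorem \cite{Ya}, choose a K\"ahler potential $\varphi_j$ with $\sup_{Q_j}\varphi_j=0$ whose Monge--Amp\`ere measure has density bounded below on $Q_j$. Put $v=(1-\varepsilon)u_j+\varepsilon\varphi_j$, with $\varepsilon S_0\ll c_0$. Then $v-h'\le C-c|r|$ on the contact set of $h'$. For large $C$, the set $\{P(h')<v+C\}$ contains half of $Q_j$. By the comparison principle it has $\nu_{h'}$-mass at least $c\varepsilon^n$. It meets the contact set inside $K_0$, which proves \eqref{corner}.

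\subsection{A potential adapted to a Gauduchon form}

Let $\Omega$ be a Gauduchon form on $E$ with $\int\omega\wedge\Omega=1$, and put $a_i=\int\gamma_i\wedge\Omega$. Add functions on $E$ to the $r_i$ to obtain $r_i'$ with $dd^cr_i'\wedge\Omega=a_i\,\omega\wedge\Omega$. For a fixed cutoff $\chi_0$, put
$$\tilde\Omega=\chi_0(r')\,\Omega\wedge\prod\sqrt{-1}\partial r_i'\wedge\bp r_i',\qquad\mu=e^*\omega\wedge\tilde\Omega,$$
normalized so that $\mu$ is a probability measure. Choose a K\"ahler potential $h=h_j$ with $\sup_{Q_j}h=0$ whose normalized Monge--Amp\`ere measure tends to $\mu$ in total variation. Put $\Theta=\theta_j+dd^ch$.

On $X_j\times X_l$, with $j,l$ large, let $\Phi$ be the envelope in \eqref{cost} for $h(x)$, $h'(y)$ and
$$H=S\sum\sqrt{1+r_i(x)^2}+h'(y)+3\tau\sum\sqrt{1+(r_i(y)+L_1)^2}+\tau\Psi_{e^{-L_1}}(e(x),e(y))+M.$$
Take $M$ large and then $L_1$ large. By \eqref{Lipschitz}, the set $\{H\le h+h'\}$ is relatively compact. It lies over a small neighborhood of $\Delta_E$, and $|r_i(y)+L_1|\le2L_1/3$ on it. Thus $h'=0$ there, and the slopes in $y$ lie in $[-3\tau,3\tau]^k$. By \eqref{toric} and Lemma~\ref{diagonal}, the right side of \eqref{cost} is at most $C\tau^{k+d}=C\tau^n$. Hence $g_x=\Phi(x,\cdot)-h(x)\le h'$ satisfies
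\begin{equation}\label{small loss}
\nu_{h'}\{g_x<h'\}\le C_1\tau^n
\end{equation}
on a set of $x$ of $\mu$-measure at least $9/10$. Shrinking this set slightly, we may assume that $h$ is bounded below on it independently of $j$ and $L_1$.

Let $l\to\infty$ with $j$ fixed, along a subsequence for which almost every $g_x$ converges. Keep those $x$ which satisfy \eqref{small loss} infinitely often. The bound $\Phi\le H$ gives $g_x\le-\tau L_1$ where $r_i(y)=-L_1+O(1)$ and $\dist(e(x),e(y))\le e^{-L_1}$. Also $g_x\le0$ for $r\in[-2L_1,0]^k$. Logarithmic convexity gives, for $0\le L\le L_1/2$,
\begin{equation}\label{dip}
g_x(y)\le C-\tau L\quad\text{if }\dist(e(x),e(y))\le e^{-L}\text{ and }r(y)\in[-L_1,-L]^k.
\end{equation}

We now fix the constants. Let $O_i\subset\T$ be the part of the cube at $(-2L,\dots,-2L)$ lying over $\B(y_i,2e^{-2dL})$, and let $m_i$ be the uniform measure on a smaller cube over $\B(y_i,e^{-2dL})$. By \eqref{Lipschitz} and compactness, these satisfy hypothesis (i) of Lemma~\ref{wells} on $X_l$ for large $l$, with $2dL$ in place of $L$ and a uniform $C_0$. Choose $N$ with
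$$Nv_0(1+32dC_0)^{-n}>C_1.$$
The constants $v_0,C_0,C_1$ do not depend on the center. So we may apply Lemma~\ref{center} with $K=256d^2N$, and put $\tau=\tau_0/N$.

Let $\mathbf W$ be the polar set of $\mathcal B_{m_0}\Phi_0$, where $m_0=K/\tau_0$. By Lemma~\ref{Bergman}(a), $\Phi_0$ has Lelong number at least $2/m_0$ on $\mathbf W$. Hence $\overline{\mathbf W\setminus\Delta_E}$ meets $\Delta_E$ in a proper analytic subset of $E$. Let $Z$ be the union of this subset with $D\cap E$. By \L ojasiewicz's inequality, Lemma~\ref{independent} applies at a point $e$ as soon as $\rho\le c\dist(e,Z)^C$. Fix $\gamma$ accordingly. None of these choices depends on $\Omega$.

Put $\lambda=\rmax(\lambda_Z,-L_2)$, with $L_2$ so large that $\lambda_Z(e(x))>2-L_2$ on a set of $\mu$-measure at least $9/10$. Let $b$ be large, take $L_1\gg bL_2$, and define on $X_j\times E$
$$g^\flat(x,z)=\sup\{g_x(y):e(y)=z,\ -L_1\le r_i(y)\le b\lambda(z)\}\le0.$$
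In a local trivialization, the supremum over a polyannulus is jointly psh in $(x,z)$ and the complexified logarithmic radii, after adding local potentials. It has bounded slopes and increases with the outer radii. Hence $\Theta+Cb\,\omega+dd^cg^\flat\ge0$.

For the retained $x$ with $\lambda_Z(e(x))>2-L_2$, the function $g^\flat(x,\cdot)$ has an isolated well of size $L=b|\lambda(e(x))|$ at $e(x)$. Indeed, for large $b$ the function $\lambda$ varies by less than $1/10$ on $\B(e(x),2\rho)$, so (W1) follows from \eqref{dip}. If (W2) failed, then $g_x\le-\tau L/8$ on $N$ sets $O_i$ as above. By Hartogs' lemma this bound, and those of Lemma~\ref{independent}, would hold on $X_l$ for large $l$ up to arbitrarily small errors. Lemma~\ref{wells}, applied to the form $\theta_l+dd^ch'$, together with \eqref{corner} would then contradict \eqref{small loss}.

\subsection{Proof of Theorem~\ref{class C}}

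Truncate $g^\flat$ from below by a very negative constant, and approximate it from above by smooth functions \cite{BK}. The loss of positivity is absorbed by doubling $\Theta$ and $C$. Condition (W2) is preserved. So is (W1) for most $x$, by Dini's lemma and the margin in \eqref{dip}. We obtain isolated wells on a set $G_j$ with $\mu(G_j)\ge1/2$.

Apply Lemma~\ref{cover} to $Z\subset E$ with $\delta$ small. On each ball $\B(e(x),\rho)$, some $\sigma_i$ is at most $e^{-L/Cb}$.

We apply Proposition~\ref{positivity}. Its proof allows the curvature bound $Cb\,\omega$ in place of $C\omega$. Indeed, the errors in Lemma~\ref{Bergman} then become $O(b)$, and the function $\psi$ is divided by $Cb$. These errors are small compared with $\gamma\tau L$ once a large constant, independent of $b$, has been subtracted from $\lambda_Z$.

Take $q=\Psi_{e^{-\gamma b}}(e(x),y)$. Since $\rho\le e^{-\gamma b}$, the hypotheses hold on any fixed relatively compact part of $\T$ for large $j$, with $\Lambda=ce^{2\gamma b}$ and with forms $\varpi_0,\varpi$ tending to $e^*\omega$. Fix $b$ so large that $b^{-d}\Lambda$ dominates the other constants, and let $j\to\infty$. We obtain on $\T$
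$$C\theta+dd^c(v+U')\ge(4\chi_G-1)e^*\omega,\qquad0\le\chi_G\le1,\quad\int\chi_G\,d\mu\ge\tfrac12.$$
Here $|U'|\le C$, the function $v/C$ is a limit of $\theta_j$-psh functions, and $C$ does not depend on $\Omega$.

Average over the compact torus and pair with $\tilde\Omega$. For an invariant function $u$, the choice of $r'$ gives
$$\int dd^cu\wedge\tilde\Omega=\sum a_i\int\frac{\partial u}{\partial r_i'}\,d\mu.$$
The integrals on the right are bounded for $u=v$ by \eqref{Lipschitz}, and for $u=U'$ by integration by parts. Hence
$$C\int_E\theta\wedge\Omega+C\sum\Bigl|\int_E\gamma_i\wedge\Omega\Bigr|\ge1$$
for every normalized Gauduchon form $\Omega$. By the minimax theorem there is a single $s$ with $\int\theta_s\wedge\Omega\ge1/C$ for all of them. Lamari's lemma gives a K\"ahler current on $E$. This completes the induction. \qed

\section{Uniform positivity near a fiber in the Fujiki class}\label{uniform section}

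Let $\pi:\X\to\Delta$ be an analytic family with $X_0$ in $\mathcal C$. Let $\theta$ be a smooth real $(1,1)$-form on $\X$, closed on the fibers, whose class on $X_{t_j}$ is K\"ahler, where $t_j\to0$ and $t_j\ne0$. Assume that
\begin{equation}\label{volumes}
\lim_j\int_{V_j}\theta^{\dim V_j}>0\quad\text{for every bounded sequence of irreducible }V_j\subset X_{t_j}.
\end{equation}

\begin{proposition}\label{uniform}
Let $W_j\subset\X$ be a bounded sequence on which $\pi-t_j$ is negligible. There are a constant $A$ and smooth functions $\varphi_W$ on $\{\dist(\cdot,W_j)<|t_j|^A\}\subset\X$ such that
$$|\varphi_W|\le A\ell,\qquad\theta+dd^c\varphi_W\ge A^{-1}\omega.$$
\end{proposition}

\begin{proof}
We use induction on $d=\dim W_j$, starting from the empty set. The statement is unaffected by negligible displacements of $W_j$.

\emph{Step 1: resolution.} Apply Lemma~\ref{generic} to the $d$-dimensional components, in a product of relative cycle spaces. They may be assumed to lie in $X_{t_j}$ and to be generic members of an analytic family. Resolve its base and then its graph by blowups. We obtain $p:\V\to C$ and $\iota:\V\to\X$ such that these components are the bimeromorphic images of moderate fibers $V$.

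There is a bounded sequence $\Sigma$ of dimension less than $d$ with the following property. For each $b$, outside the $|t_j|^b$-neighborhood of $\Sigma$ the map $\iota$ embeds the union of the $V$ with moderate geometry.

Let $D$ be an effective exceptional divisor on $\V$ with $-D$ relatively ample. Off $D$, the current $dd^c\log|s_D|^2$ is the restriction of a smooth closed form $\gamma_D$, and we may assume $\gamma_D+C\iota^*\omega\ge c\,\omega_\V$ on the fibers.

Fix one $V$, and put $\varpi=\iota^*\omega|_V$. The manifold $V$ is K\"ahler. Add a negligible K\"ahler form to $\iota^*\theta|_V$, and denote the result again by $\theta$. Its class is K\"ahler, and its volume is bounded above and, by \eqref{volumes}, below. In Steps 2 and 3 we assume $d\ge1$ and prove that
\begin{equation}\label{goal}
\int_V\theta\wedge\Omega\ge c\int_V\varpi\wedge\Omega\quad\text{for every Gauduchon form }\Omega\text{ on }V.
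\end{equation}

\emph{Step 2: isolated wells.} For smooth $h$ on $V$ and $0<\tau\le1$, put
$$\Phi=P\bigl(\min(h(x),\tau\Psi_r+M)\bigr),$$
with $M$ large and then $r$ very small, both depending on $j$ and $h$. The volumes of $\mathbb P(TV)$ are bounded. By \eqref{cost} and Lemma~\ref{diagonal},
\begin{equation}\label{cost V}
(\nu_h\otimes\nu_0)\{\Phi<h\}\le C\tau^d.
\end{equation}
Since $\Phi\le h$, logarithmic convexity between the radii $r$ and $R_0$ gives
\begin{equation}\label{pole V}
\Phi(x,y)-h(x)\le\tau\log(|x-y|+r)+O(\ell).
\end{equation}
Let $C_1$ be such that \eqref{cost V} implies $\nu_0\{\Phi(x,\cdot)<h(x)\}\le C_1\tau^d$ for three quarters of all $x$ with respect to $\nu_h$. With $C_0$ from Corollary~\ref{Lelong}, choose $N$ such that $N\nu_0(V)(1+32dC_0)^{-d}>C_1$.

Let $\Phi_0$ be the envelope for $h=0$ and a small $\tau_0$, and put $m_0=256d^2N/\tau_0$. Lemma~\ref{Bergman}(d) attaches a bounded sequence $\mathbf W$ to $\mathcal B_{m_0}\Phi_0$. Make the pair $(c_j,\mathbf W)$ generic. Then $\mathbf W\subset V'\times V'$ for a fiber component $V'$ negligibly close to $V$. Put
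$$\mathbf W^-=\overline{\mathbf W\setminus\Delta_{V'}},\qquad Z=\{x:(x,x)\in\mathbf W^-\}.$$

We claim that $Z\ne V'$ for a suitable $\tau_0$. The manifolds $V_j$ converge as cycles, and the ramification loci of local linear projections have bounded volume. Hence, outside a set of arbitrarily small volume, $V_j$ is covered by boundedly many smoothly convergent graphs. Since $\nu_0\le C\omega^d$, its limit on one of these charts is a nonzero measure with bounded density. This measure does not depend on $\tau_0$.

Suppose $Z=V'$. Then $\mathbf W$ has a component strictly containing the diagonal. By Lemma~\ref{Bergman}(a),(d), the hypothesis of Lemma~\ref{removal} holds in the chart, with $m=m_0$ and $r$ a large power of $|t_j|$. By \eqref{Lebesgue}, the left side of \eqref{cost V} is then at least $cN'\tau_0^d$, where $N'$ is arbitrary and $\tau_0$ is small in terms of $N'$. This is impossible for large $N'$, which proves the claim.

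Thus $Z$ is a bounded sequence of dimension less than $d$. By genericity and \L ojasiewicz's inequality, if $\dist(x,Z)\ge|t_j|^a$ then $\dist((x,x),\mathbf W^-)\ge|t_j|^{a'}$ for some $a'$. At such points Lemma~\ref{independent} applies with $\tau=\tau_0/N$ and $L=b\ell$, for all large $b$. By \eqref{pole V}, Lemma~\ref{wells} and the choice of $N$, we conclude:
\begin{quote}
If $\dist(x,Z)\ge|t_j|^a$ and $\nu_0\{\Phi(x,\cdot)<h(x)\}\le C_1\tau^d$, then $\Phi(x,\cdot)-h(x)$ has an isolated well of size $b\ell$ at $x$.
\end{quote}
Here $b$ depends on $a$ but not on $h$.

\emph{Step 3: proof of \eqref{goal}.} The induction hypothesis applies to $\iota(Z)$. For large $A'$, the function $\rmax(\varphi_{\iota Z},\lambda_{\iota Z}+A'\ell)$ extends by its second argument to a $C\omega$-psh function near $X_0$. It equals $\varphi_{\iota Z}$ within distance $|t_j|^{a-1}$ of $\iota(Z)$, for some $a$. Hence there is a cutoff $\chi$ on $V$, supported in $\{\dist(\cdot,Z)\ge|t_j|^a\}$, such that
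\begin{equation}\label{near Z}
\int\theta\wedge\Omega\ge c\int\varpi\wedge\Omega-C\int\chi\varpi\wedge\Omega.
\end{equation}

By Yau's theorem, choose $h$ with $\Theta=\theta_h>0$ and with $\Theta^d$ close, after normalization, to the normalized measure $\chi\varpi\wedge\Omega$. Step 2 gives isolated wells on a set $G$ carrying at least half of this measure. Approximate the continuous function $\Phi-h$ uniformly from above by a smooth one, doubling $\Theta$ to absorb the loss.

Apply Lemma~\ref{cover} to $X_0\subset\X$, with $\delta$ negligible. On $V$ use the forms $C\iota^*\kappa_i+\gamma_D$. They satisfy \eqref{torsion}, because $\gamma_D$ is closed. Their volumes are bounded by the Chern--Levine--Nirenberg inequality. On each ball $\B(x,\rho)$ some $\sigma_i$ is at most $|t_j|^{1/C}$.

Now apply Proposition~\ref{positivity} with $M=V$, $\varpi_0=\varpi$ and $q=\Psi_R(\iota x,\iota y)$, where $\Psi_R$ is taken on $\X\times\X$ and $R$ is a small constant. Since $\rho\to0$, we have $\Lambda=cR^{-2}$. Pairing with $\Omega$ gives, for every $\eta>0$,
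$$\int\chi\varpi\wedge\Omega\le C_\eta\int\theta\wedge\Omega+\eta\int\varpi\wedge\Omega.$$
Together with \eqref{near Z}, this proves \eqref{goal}.

\emph{Step 4: regularization and gluing.} By \eqref{goal} and Lamari's lemma, the class of $\theta$ contains a current dominating $c\varpi$. Adding a small multiple of $\log|s_D|^2$ gives $\varphi$ with $\sup\varphi=0$ and $\iota^*\theta+dd^c\varphi\ge c\,\omega_\V$ on $V$.

The constant $c$ does not depend on $j$. So Lemma~\ref{Bergman}(b) applies with a \emph{fixed} $m$, and gives $\psi\le O(\ell)$ with $\iota^*\theta+dd^c\psi\ge c'\omega_\V$. Let $W'$ be the union of $\Sigma$, the lower-dimensional components of $W$, and the images of the sets given by Lemma~\ref{Bergman}(d) for all $V$. It is bounded, of dimension less than $d$. If $d=0$, take $\psi=0$ and $W'=\varnothing$.

Fix $b$. Outside the $|t_j|^b$-neighborhood of $W'$, the function $\psi$ is $O(\ell)$ and has moderate derivatives. Extend it by a normal retraction, and add a large moderate multiple of the squared distance to $W$. This gives $\tilde\psi$ on a tube of non-negligible radius in $\X$, with $\theta+dd^c\tilde\psi\ge c\,\omega$. The constant $c$ and the upper bound $\tilde\psi\le A\ell$ do not depend on $b$. For small $\varepsilon$ put
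$$\varphi_W=\rmax\bigl(\tilde\psi+\varepsilon\lambda_{W'},\ \varphi_{W'}-A'\ell\bigr).$$
Choose $A'$ so that the first argument dominates near the outer boundary of the domain of $\varphi_{W'}$. Then choose $b$ so that the second dominates within distance $2|t_j|^b$ of $W'$. The function $\varphi_W$ has the required properties.
\end{proof}

If the fibers satisfy the $\partial\bp$-lemma, the Hodge filtration $F^\bullet$ is holomorphic and satisfies Griffiths transversality. The Bott--Chern numbers are constant, so smooth sections of $H^{1,1}_\R$ have smooth families of closed $(1,1)$-representatives \cite{AT}. A section $\alpha_t$ is \emph{parallel} along a path if $\dot\alpha_t\in H^{2,0}\oplus H^{0,2}$. By \cite[Theorem~0.9]{DP}, in a family of K\"ahler manifolds over a connected curve, the K\"ahler cones are invariant under parallel transport outside a countable set.

\begin{corollary}\label{ddbar}
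Theorems~\ref{main} and~\ref{quantitative} hold for families of $\partial\bp$-manifolds.
\end{corollary}

\begin{proof}
Let $G\subset B$ be the set of points having a punctured neighborhood of K\"ahler fibers. It is open and nonempty. Let $0$ be a boundary point of a small round disk contained in $G$. Some segment in this disk ending at $0$ avoids the non-K\"ahler points and the countable set above. Hence there is a section $\alpha_t$ near $0$, parallel along rays, which is K\"ahler on the segment. Represent it by a smooth form $\theta$ on $\X$. Since $\alpha_t^n$ is constant, Theorem~\ref{class C} shows that $X_0$ belongs to $\mathcal C$.

Let $\Lambda$ be the open set of $t\ne0$ for which $\alpha_t$ is K\"ahler. Every sequence $t_j\to0$ in $\Lambda$ satisfies \eqref{volumes}. Indeed, a bounded sequence $V_j$ of dimension $d$ has a constant real homology class $v$. This class annihilates $F^{d+1}H^{2d}$ at the points $t_j$, hence for all $t$. Thus $\alpha_t^d\cdot v$ is constant, and it is positive.

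Apply Proposition~\ref{uniform} to $W_j=X_{t_j}$. It shows that $\Lambda$ contains a disk of non-negligible radius about $t_j$. If nonzero boundary points of $\Lambda$ accumulated at $0$, we could choose $t_j\in\Lambda$ negligibly close to them, a contradiction. Hence $\Lambda$ contains a punctured neighborhood of $0$, and $0\in G$.

It follows that $G=B$, and the argument applies at every point of $B$. The constant in Theorem~\ref{quantitative} is uniform because it exists along every sequence.
\end{proof}

\section{Gauduchon masses and the period map}\label{period section}

\begin{theorem}\label{limits}
Let $\pi:\X\to\Delta$ be an analytic family whose K\"ahler fibers accumulate at $0$. Then $X_0$ belongs to $\mathcal C$.
\end{theorem}

We may assume $n\ge2$ and shrink $\Delta$ freely. Let $U\subset\Delta\setminus\{0\}$ be the K\"ahler locus. For a smooth family of Gauduchon forms $\Omega_t$ and for $t\in U$, put
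$$m_t(\alpha)=\int_{X_t}T\wedge\Omega_t,\qquad\alpha\in H^{1,1}(X_t,\R),$$
where $T$ is any closed $(1,1)$-form in $\alpha$. K\"ahler classes satisfy $|\alpha|\le Cm_t(\alpha)$.

Suppose that K\"ahler classes of volume $1$ on $X_{t_j}$ have bounded $m_{t_j}$. Their representatives of constant trace are then bounded as currents, and satisfy a uniformly overdetermined elliptic system. They are therefore bounded in $C^\infty$. By Theorem~\ref{class C},
\begin{equation}\label{criterion}
\text{the fiber over }\lim t_j\text{ belongs to }\mathcal C.
\end{equation}

\begin{lemma}\label{mass formula}
The bundles $F^2\subset F^1\subset H^2(X_0,\C)$ on $U$ extend holomorphically to $\Delta$. One can choose $\Omega_t$ so that
$$m_t(\alpha)=S_t(\alpha)+\operatorname{Re}h_t(\alpha),$$
where $S_t$ and $h_t$ are linear forms on $H^2$, $S_t$ is smooth in $t$, and $h_t$ is meromorphic with no pole outside $0$. Moreover $|h_t'([\sigma])|\le C\|\sigma\|_\infty$ for every holomorphic two-form $\sigma$ on $X_t$, $t\in U$.
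\end{lemma}

\begin{proof}
Choose a trivialization whose Beltrami differentials are holomorphic in $t$. Restriction to $T^{0,1}X_t$ gives holomorphic families of maps $r_t:A^k\to A^{0,k}(X_0)$, and $D_t=r_td$ is a holomorphic family of Dolbeault operators on $A^{0,\bullet}(X_0)$. Represent $H^2$ by a fixed space of closed forms $\xi$. Then $\xi\in F^1_t$ means that $r_t\xi=D_t\gamma$ for some $\gamma$. For real $\xi$,
$$m_t(\xi)=\int\xi\wedge\Omega_t-2\operatorname{Re}L_t(\gamma),\qquad L_t(\gamma)=\int d(\gamma_t^{0,1})\wedge\Omega_t,$$
where $\gamma_t^{0,1}$ is the $(0,1)$-part on $X_t$. The form $L_t$ vanishes on $\operatorname{im}D_t$, and on $\ker D_t$ if $t\in U$.

We may impose $\bp^*\gamma=0$. Solving the projection of the equation to $\operatorname{im}\bp$ gives
$$\gamma=Q_tr_t\xi+E_t\gamma_0,\qquad D_tE_t\gamma_0=(1-D_tQ_t)r_t\xi.$$
Here $\gamma_0$ is harmonic on $X_0$, the operators $Q_t,E_t$ are holomorphic in $t$, and $E_0$ is the identity.

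The kernels of $D_tE_t$ for $t\ne0$ extend to a holomorphic subbundle $\mathcal N$ of rank $b_1/2$. Its fiber $\mathcal N_0$ is the image of the injective map $H^1(X_0,\R)\to H^1(X_0,\OO)$. Fix a complement $\mathcal H$ of $\mathcal N_0$. We can take $\gamma_0\in\mathcal H$, and it is then a meromorphic linear function of $\xi$. The solvability condition is meromorphic too, so $F^1$ extends.

The map $\gamma\mapsto\partial\gamma+\bp\bar\gamma$ is injective on $\mathcal H$ modulo $dd^c$ of functions. Indeed, an element of its kernel differs by a $\bp$-exact form from the $(0,1)$-part of a closed real one-form. Hence there are real $dd^c$-closed $(n-1,n-1)$-forms dual to the image of a real basis of $\mathcal H$. They extend smoothly to $dd^c$-closed forms on the fibers, since the image of $dd^c$ in top degree consists of the forms of integral zero. Adding small multiples of them to $\Omega_t$, we make $L_tE_t|_{\mathcal H}$ independent of $t$. The formula follows, with $h_t(\xi)=-2L_0(\gamma_0)$.

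Closed holomorphic two-forms are the kernel of a holomorphic family of operators with injective symbol. So for $t\ne0$ they are spanned by holomorphic families $\sigma_t^i$ of closed forms which remain independent at $0$. In particular $F^2$ extends.

If $\eta_t$ is a holomorphic family of closed forms with $r_t\eta_t=0$, then for the class $[\eta_t]$ we can choose $\gamma$ holomorphic on all of $\Delta$. Thus $h_t([\eta_t])$ is holomorphic at $0$. This applies to $\sigma_t^i$ and to $\partial_t\sigma_t^i$. Hence
$$h_t'([\sigma_t^i])=\partial_t\bigl(h_t([\sigma_t^i])\bigr)-h_t([\partial_t\sigma_t^i])$$
is bounded.
\end{proof}

Let $O$ be a connected component of $U$. For $t\in O$, let $\mathcal K_t$ be the parallel transport of the K\"ahler cone of a very general fiber. It is the K\"ahler cone of $X_t$ outside a countable set. Fix a very general $t_*\in O$ and a K\"ahler class $\alpha_*$ on $X_{t_*}$. The class of every subvariety $V\subset X_{t_*}$ is a Hodge class throughout $O$. For $\alpha\in\mathcal K_t$, put
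$$f(\alpha)=\inf_{V}\Bigl(\frac{\alpha^d\cdot V}{\alpha_*^d\cdot V}\Bigr)^{1/d},\qquad d=\dim V\ge1.$$
This function is invariant under parallel transport. It is homogeneous, increasing, positive and continuous, and $f(\alpha)^n\le C\alpha^n$. By the numerical characterization of the K\"ahler cone \cite[Theorem~0.1]{DP}, it tends to zero at the boundary of $\mathcal K_t$. Thus
$$M(t)=\min_{\alpha\in\mathcal K_t}\frac{m_t(\alpha)}{f(\alpha)^{1/2}(\alpha^n)^{1/2n}}$$
is positive and continuous on $O$. A minimizer $\beta$ with $\beta^n=1$ satisfies $|\beta|\le Cm_t(\beta)\le C'M(t)$.

\begin{lemma}\label{supersolution}
On $O$ we have $\partial_t\partial_{\bar t}M\le CM$ in the viscosity sense, with $C$ uniform.
\end{lemma}

\begin{proof}
Fix $t_0\in O$ and $\alpha\in\mathcal K_{t_0}$, and put $z=t-t_0$. Let $\alpha^0_t$ be the transport of $\alpha$ along rays from $t_0$. At $t_0$ we have $\partial_{\bar t}\alpha^0=\sigma\in H^{2,0}$. The class $\zeta=\partial_t\partial_{\bar t}\alpha^0$ is of type $(1,1)$, because $\partial_{\bar t}\alpha^0$ is a section of $F^1$ whose value at $t_0$ lies in $F^2$. Let $\alpha_t$ be the transport of $\alpha-|z|^2\zeta$. Then $\partial_t\partial_{\bar t}\alpha_t=0$ at $t_0$.

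Since $(\alpha^0_t)^d\cdot V$ is constant,
$$-\alpha^{d-1}\zeta\cdot V=(d-1)\,\sigma\bar\sigma\alpha^{d-2}\cdot V\ge0.$$
The sign follows by transporting $\sigma$ and $\alpha$ to $t_*$. Also $C\alpha\pm\zeta\in\mathcal K_{t_0}$ for some $C$. Hence, with $\vartheta^2=\sigma\bar\sigma\alpha^{n-2}/\alpha^n$,
$$f(\alpha_t)\ge f(\alpha)-O(|z|^4),\qquad\alpha_t^n=\alpha^n\bigl(1+n(n-1)\vartheta^2|z|^2+O(|z|^4)\bigr).$$

By Lemma~\ref{mass formula}, $\partial_t\partial_{\bar t}\bigl(h_t(\alpha_t)\bigr)=h'_{t_0}(\sigma)$ at $t_0$. Therefore
$$|\partial_t\partial_{\bar t}\,m_t(\alpha_t)|\le C\bigl(m_{t_0}(\alpha)+\|\sigma\|_\infty\bigr).$$

If $\alpha$ is K\"ahler, choose a K\"ahler form $T\in\alpha$ with $T^n$ proportional to $\omega^n$. Then $\int|\sigma|_T^2\,\omega^n\le C\vartheta^2$ and $|\sigma|_\omega\le C|\sigma|_T\operatorname{tr}_\omega T$; compare \cite[Section~2]{LS1}. H\"older's inequality and the mean-value inequality give
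\begin{equation}\label{two form}
\|\sigma\|_\infty\le C\|\sigma\|_{L^{2/3}}\le C\vartheta\,m_{t_0}(\alpha).
\end{equation}
This holds for every holomorphic two-form, and by continuity for all $t_0\in O$ and $\alpha\in\mathcal K_{t_0}$.

Take $\alpha$ to be a minimizer. We have found a smooth function touching $M$ from above at $t_0$, whose $\partial_t\partial_{\bar t}$ there is at most
$$M(t_0)\bigl(C+C\vartheta-\tfrac{n-1}2\vartheta^2\bigr)\le C'M(t_0).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limits}]
Let $t_1\in\Delta$ be a boundary point of $O$. If $M$ does not tend to $+\infty$ at $t_1$, then $X_{t_1}$ belongs to $\mathcal C$ by \eqref{criterion}. The nearby fibers then satisfy the $\partial\bp$-lemma \cite{AT}, and by Corollary~\ref{ddbar} the point $t_1$ is isolated in $\Delta\setminus O$. Positive supersolutions extend across such points.

Put $M=+\infty$ on the rest of $\Delta\setminus O$. The result is a positive lower semicontinuous supersolution of $\partial_t\partial_{\bar t}M\le CM$ on $\Delta$. Locally it is a logarithmic potential plus a continuous function. Hence $\Delta\setminus O$ is polar, and
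\begin{equation}\label{Lp}
M\in L^p_{\rm loc}(\Delta)\quad\text{for all }p<\infty.
\end{equation}

Let $t\in O$, let $\beta$ be a minimizer with $\beta^n=1$, and let $\sigma\in F^2_t$ and $\sigma'\in\overline{F^1_t}$. Since $\sigma'\bar\sigma\beta^{n-2}=0$, inequality \eqref{two form} gives
$$|\sigma|^2\le CM^2\,\sigma\bar\sigma\beta^{n-2}\le CM^n|\sigma-\sigma'|\,|\sigma|.$$
So the determinant of $F^2_t\oplus\overline{F^1_t}\to H^2$ is at least $cM^{-C}$ in absolute value. It is smooth on $\Delta$, and by \eqref{Lp} it cannot vanish at $0$. Thus the Hodge decomposition of $H^2$, and parallel transport in $H^{1,1}_\R$, extend smoothly across $0$.

Since $\Delta\setminus O$ is polar, almost every punctured ray from $0$ and almost every circle about $0$ lie in $O$. Choose a section $\alpha_t$, parallel along rays, which lies in $\mathcal K_t$ along one such ray and has $\alpha_t^n=1$. The holonomy around small sectors is close to the identity, and the cones are open. Hence $\alpha_t\in\mathcal K_t$ for almost every small $t$.

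By \cite{Po16}, the class $n(\alpha_t\beta^{n-1})\beta-\alpha_t$ is pseudo-effective. So $0<m_t(\alpha_t)\le CM(t)^n$ almost everywhere. By Lemma~\ref{mass formula}, $m_t(\alpha_t)$ is a smooth function divided by a power of $|t|^2$. Its Taylor expansion and \eqref{Lp} show that it is bounded. Now \eqref{criterion} applies.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{quantitative}}\label{proof section}

\begin{proof}
Let $t$ lie in the closure of the K\"ahler locus. By Theorem~\ref{limits}, $X_t$ belongs to $\mathcal C$. Hence all fibers over a disk about $t$ satisfy the $\partial\bp$-lemma, and one of them is K\"ahler. Corollary~\ref{ddbar} proves both theorems over this disk. In particular the closure of the K\"ahler locus is open. Since $B$ is connected, this closure is all of $B$, and the theorems follow.
\end{proof}

\begin{thebibliography}{DDL}

\bibitem[AT]{AT} D. Angella and A. Tomassini, \emph{On the $\partial\bar\partial$-lemma and Bott--Chern cohomology}, Invent. Math. 192 (2013).

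\bibitem[Ba1]{Ba75} D. Barlet, \emph{Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie}, Lecture Notes in Math. 482 (1975).

\bibitem[Ba2]{Ba15} D. Barlet, \emph{Two semi-continuity results for the algebraic dimension of compact complex manifolds}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Be]{Be} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

\bibitem[Bn]{Bn} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

\bibitem[BM]{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

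\bibitem[Ch]{Ch} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).

\bibitem[DDL]{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{The metric geometry of singularity types}, J. Reine Angew. Math. 771 (2021).

\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[Do]{Do} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier 16 (1966).

\bibitem[Fu]{Fu} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978).

\bibitem[GZ]{GZ} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).

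\bibitem[Hi1]{Hi62} H. Hironaka, \emph{An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. 75 (1962).

\bibitem[Hi2]{Hi75} H. Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. 97 (1975).

\bibitem[KS]{KS} K. Kodaira and D. C. Spencer, \emph{On deformations of complex analytic structures III}, Ann. of Math. 71 (1960).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Seshadri's criterion and openness of ampleness}, preprint (2021).

\bibitem[La]{La} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).

\bibitem[Li1]{Li1} M.-L. Li, \emph{Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.

\bibitem[Li2]{Li2} M.-L. Li, \emph{Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, II}, arXiv:2611.35598.

\bibitem[LS1]{LS1} K. Liu and Y. Shen, \emph{Limits of hyperk\"ahler manifolds and moduli spaces of sheaves on K3 surfaces}, arXiv:2605.18065.

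\bibitem[LS2]{LS2} K. Liu and Y. Shen, \emph{Families of compact complex manifolds with a K\"ahler fibre}, arXiv:2612.03350.

\bibitem[Ma]{Ma} L. Manivel, \emph{Un th\'eor\`eme de prolongement $L^2$ de sections holomorphes d'un fibr\'e hermitien}, Math. Z. 212 (1993).

\bibitem[OT]{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987).

\bibitem[Pa]{Pa} M. P\u aun, \emph{Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites}, Math. Ann. 310 (1998).

\bibitem[Po1]{Po13} D. Popovici, \emph{Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent. Math. 194 (2013).

\bibitem[Po2]{Po16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem[Sk]{Sk} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).

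\bibitem[SV]{SV} A. Soldatenkov and M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint (2024).

\bibitem[Va]{Va} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).

\bibitem[XZ]{XZ} M. Xia and K. Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.

\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834 (2004).

\end{thebibliography}

\end{document}
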